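\documentclass{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\fG}{\mathfrak G}
\newcommand{\ff}{\mathfrak f}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}
\title{The Size of Integral Points on Hyperelliptic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in\Z[X]$ be squarefree of degree $n\ge3$, with leading coefficient $a_n$, discriminant $\Delta$ and height $H$. We give explicit bounds for the integral points on $Y^2=f(X)$. For odd $n$ they take the form $\log|X|\ll|a_n^{n-1}\Delta|^{1+\eps}\log 2H$, with an exponent of $\Delta$ that is independent of $n$. We also construct, in every degree, integral points with $|X|\gg H^4$. Assuming Vojta's inequality for points of bounded degree, whose proof has recently been announced, we show that the optimal exponent of $H$ tends to $4$ as $n\to\infty$.
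\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be the affine curve
\begin{equation}\label{eqn:C}
C:\ Y^2=f(X)=a_nX^n+\dots+a_0,
\end{equation}
where $f\in\Z[X]$ has degree $n\ge3$ and discriminant $\Delta\ne0$, and put $H=\max|a_i|$. Baker \cite{Baker} was the first to bound the integral points on $C$. In the fully explicit general estimates now available \cite{BEG}, \cite{BBG}, the bound for $\log|X|$ has order $H^{50n^4}$. Bugeaud, Mignotte, Siksek, Stoll and Tengely \cite[Theorem 3]{BMSST} gave a bound in terms of regulators. It has order $R^3\log R$, where $R$ bounds the regulators of three fields of degree up to $2n(n-1)$.

In this paper we improve these estimates in two ways.
\begin{enumerate}
\item[(i)] We bound $\log|X|$ by the first power of one relative regulator or, for odd $n$, by the square of the relative regulator of a quadratic extension of $\Q[X]/(f)$. This is Theorem~\ref{thm:reg}.
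\item[(ii)] We determine the true order of growth of $|X|$ for large $n$, subject to Vojta's inequality.
\end{enumerate}
Part (i) is unconditional, and needs neither a rational point nor a Mordell--Weil basis. It has the following consequences for an integral point $(X,Y)$ on $C$ with $X\ne0$.

\begin{thm}\label{thm:odd}
Suppose that $n$ is odd, and let $Q=|a_n^{n-1}\Delta|$. Then
\[
\log|X|\le\exp(10^6n^4)\;Q\,(\log8Q)^{2n}\log8H.
\]
\end{thm}

\begin{thm}\label{thm:all}
For any $n\ge3$, let $Q=|a_n^{n-1}\Delta^{n-2}|$. Then
\[
\log|X|\le\exp(10^5n^7)\;Q^{1/2}(\log8Q)^{n(n-1)/2}\log8H.
\]
\end{thm}

The exponent $50n^4$ of $H$ is thus replaced by $3n-3+\eps$ for odd $n$, and by $(n-1)(n-\frac32)+\eps$ for all $n$.

For part (ii), let $\theta(n)$ be the infimum of the $\theta$ such that $|X|\ll_{n,\theta}H^\theta$ for all curves \eqref{eqn:C} of degree $n$ and all their integral points. The upper bound for $\theta(n)$ uses the following statement, conjectured by Vojta \cite{Vojta}.
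\begin{enumerate}
\item[(V)] Let $W$ be a smooth projective variety over a number field, $D$ a simple normal crossings divisor, $L$ a big divisor, $r\ge1$ and $\eps>0$. For all points $P$ of degree at most $r$ outside a proper closed subset,
\[
h_{K_W+D}(P)\le N^{(1)}_D(P)+d(P)+\eps h_L(P)+O(1).
\]
\end{enumerate}
Here heights are absolute, $N^{(1)}_D$ is the truncated counting function, and $d(P)$ is the logarithmic root discriminant of the field of $P$. The closed subset and the constant may depend on all the data, including $r$.

\begin{thm}\label{thm:sharp}
\textup{(a)} We have $\theta(n)\ge4$ for every $n\ge3$.

\textup{(b)} If \textup{(V)} holds, then $\theta(n)$ is finite for every $n\ge3$, and
\[
\lim_{n\to\infty}\theta(n)=4.
\]
\end{thm}

A proof of (V) was announced by OpenAI in December 2026; see the introduction of \cite{Mello} for this and a related announcement. We have not verified it, so we keep (V) as a hypothesis. It is used only for Theorem~\ref{thm:sharp}(b).

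We should also say what is not achieved. We do not determine $\theta(n)$ for any fixed $n$. Without (V), our exponent of $\Delta$ still grows with $n$ when $n$ is even. Finally, our numerical constants are too large to help with computations such as those of \cite{BMSST}.

The paper is organized as follows. Section~\ref{sec:history} describes earlier work. Section~\ref{sec:descent} attaches quadratic extensions to an integral point. Sections~\ref{sec:size}--\ref{sec:bundle} prepare for Section~\ref{sec:upper}, where the point is bounded in terms of their regulators. Section~\ref{sec:vojta} deduces from (V) an inequality with moving targets, and Section~\ref{sec:lower} constructs large integral points. Theorems~\ref{thm:odd}--\ref{thm:sharp} are proved in Section~\ref{sec:proofs}.

\section{History of the Problem}\label{sec:history}

The usual approach to \eqref{eqn:C} forms a unit equation from three roots of $f$ and applies linear forms in logarithms. Voutier \cite{Voutier} saw that the regulators of fields involving only two roots suffice. Bugeaud \cite{Bugeaud} developed this idea, and \cite{BMSST} made it explicit. In the resulting bounds the exponent of $\Delta$ grows with $n$. Pasten \cite{Pasten} recently obtained a bound for cubic Thue--Mahler equations that is essentially linear in the regulator. For the curves $Y^2=X^3+k$ his result is stronger than Theorem~\ref{thm:all}.

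We use no unit equation and no lower bound for linear forms in logarithms. This lets us work with divisors at infinity that need not be torsion, which is the source of the gain in Theorem~\ref{thm:odd}. Replacing a unit group by one element, found by the box principle, is an idea of Bombieri \cite{Bombieri}. Our determinant is an interpolation determinant in the manner of Laurent \cite{Laurent}. The passage from filtrations to semistable bundles on a ramified cover comes from Faltings and W\"ustholz \cite{FW}.

It is a routine consequence of (V) that $\theta(n)$ is finite. The difficulty in Theorem~\ref{thm:sharp}(b) is that the exceptional set in (V) may depend on $r$, and so on $n$. We deal with this by a geometric inequality that holds on every subvariety. For curves it is the theorem of Yamanoi \cite{Yamanoi} and McQuillan, of which a proof by curvature has recently appeared \cite{Curv}. Chudnovsky \cite{Chud} estimates counting functions and discriminants together, much as we do, in his work on Thue equations.

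\section{Descent}\label{sec:descent}

Regard $\Qb$ as a subfield of $\C$, and let $\fG$ be its Galois group over $\Q$. Let $\rho_1,\dots,\rho_n$ be the roots of $f$, so that $\fG$ acts on the indices. Put
\[
\alpha_i=4a_n\rho_i,\qquad A=8H.
\]
The $\alpha_i/4$ are algebraic integers, and $|\alpha_i|\le A$. Until the end of Section~\ref{sec:upper}, $x$ is a rational integer with $|x|\ge2A$. In the application, $x=4a_nX$.

For $S\subseteq\{1,\dots,n\}$ of even cardinality, the Laurent series
\[
w_S=z^{-|S|/2}\prod_{i\in S}(1-\alpha_iz)^{1/2}
\]
has algebraic integer coefficients. Its value $\xi_S$ at $z=1/x$ satisfies $\xi_S^2=\prod_{i\in S}(x-\alpha_i)$. Let $G=\{\pm1\}^n/\pm1$, a group of order $N=2^{n-1}$ with characters $\chi_S(g)=\prod_{i\in S}g_i$. Each $\sigma\in\fG$ permutes the numbers $(1-\alpha_i/x)^{1/2}$ up to sign. Hence there is $g_\sigma\in G$ such that
\[
\sigma(\xi_S)=\chi_S(g_\sigma)\,\xi_{\sigma S}\qquad\text{for all }S.
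\]
For complex conjugation, $g_\sigma=1$.

Fix a $\fG$-stable family $\cS$ of $m\ge2$ non-empty subsets of even cardinality. The main examples are the family $\cS_1$ of subsets of size $n-1$, when $n$ is odd, and the family $\cS_2$ of all pairs. The group $\fG$ acts on $I=\cS\times\{\pm1\}$ by
\[
\sigma(S,s)=(\sigma S,s\chi_S(g_\sigma)).
\]
Let $K_S$ be the fixed field of the stabilizer of $S$, and let $L_S=K_S[T]/(T^2-\xi_S^2)$. Put $R_S=\Reg(L_S)/\Reg(K_S)$ if $L_S$ is a field, and $R_S=\Reg(K_S)$ otherwise. Put $\ff_S=|\disc L_S/\disc K_S|$. With $S$ running over representatives of the orbits in $\cS$, define
\[
R=\prod R_S,\qquad \ff=\prod\ff_S.
\]

\begin{lem}\label{lem:local}
Let $p>n$ be prime, and let $v$ be the valuation of the maximal unramified extension of $\Q_p$. Over this field write $f=p^c\prod f_j$, with $f_j$ primitive and irreducible of degree $n_j$. Let $X\in\Z$, and let $b$ be the number of $j$ with $v(f_j(X))>0$. Then
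\[
v(\Delta)\ge\sum(n_j-1)+b(b-1)+c.
\]
\end{lem}
\begin{proof}
We have $\Delta=p^{(2n-2)c}\prod\disc f_j\prod_{i<j}\mathrm{Res}(f_i,f_j)^2$. Either $f_j$ or its reciprocal is monic up to a unit, and it defines a totally ramified extension. So $v(\disc f_j)\ge n_j-1$. Two factors with the common root $X$ modulo $p$ have resultant divisible by $p$.
\end{proof}

\begin{lem}\label{lem:cond}
Let $x=4a_nX$, where $(X,Y)$ is an integral point on $C$. Then $\ff\le(2mn)^{2mn}Q$, where $Q=|a_n^{n-1}\Delta|$ for $\cS_1$ and $Q=|a_n^{n-1}\Delta^{n-2}|$ for $\cS_2$.
\end{lem}
\begin{proof}
The $p$-part of the discriminant of an \'etale algebra of degree $d$ is at most $(pd)^d$. So the primes $p\le n$ contribute at most $(2mn)^{2mn}$.

For $p>n$ the ramification is tame. A generator $\tau$ of inertia acts on the $\sqrt{X-\rho_i}$ by a signed permutation, and we let it act in the same way on independent symbols $e_i$. It multiplies $e_1\cdots e_n$ by $(-1)^{v(a_n)}$. A tame discriminant exponent is the degree minus the number of orbits of $\tau$. Therefore $v(\ff)$ is the rank of $\tau-1$ on the span of the monomials $\prod_{i\in S}e_i$, $S\in\cS$.

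The cycles of $\tau$ correspond to the $f_j$. A cycle has sign product $-1$ exactly when $f_j(X)$, divided by the leading coefficient of $f_j$, has odd valuation. The number of $j$ with $v(f_j(X))$ odd is at most $b$ and is congruent to $c$ modulo $2$, so it is at most $b(b-1)+c$. At most $v(a_n)$ leading coefficients are non-units. By Lemma~\ref{lem:local}, the rank $r$ of $\tau-1$ on the span of the $e_i$ satisfies
\[
r\le v(\Delta)+v(a_n).
\]

Consider $\cS_1$. If $v(a_n)$ is even then $v(\ff)=r$. If it is odd, $v(\ff)$ is the rank of $\tau+1$ on the span of the $e_i$. This is at most $n$, which suffices unless $v(\Delta)=0$. In that case $\tau$ is diagonal with an entry $-1$, and the rank is at most $n-1$.

Consider $\cS_2$. Decompose $\tau$ into cycles, and note that two sign changes form a product of two reflections $e_i\leftrightarrow\pm e_j$. Thus $\tau$ is a product of $r$ reflections, all of this type except for one sign change when $v(a_n)$ is odd. On the span of the $e_ie_j$, the fixed spaces of the two types have codimension $n-2$ and $n-1$ respectively. So $v(\ff)\le(n-2)r+v(a_n)$, as required.
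\end{proof}

\section{Sizes of Functions}\label{sec:size}

Put $t=1/z$, and let $\cK\subset\Qb((z))$ be the field generated over $\Qb(t)$ by all the $w_S$. It is Galois with group $G$, where $gw_S=\chi_S(g)w_S$. Let $\Gamma$ be the corresponding smooth projective curve. It is ramified only over the $\alpha_i$, so its genus $\gamma$ satisfies $2\gamma-2=N(n-4)/2$. The $N$ points over $t=\infty$ are called \emph{cusps}. They correspond to the valuations $\phi\mapsto\ord(g\phi)$, where $\ord$ is the order in $z$. The ring of functions regular away from the cusps is $\OO=\bigoplus_S\Qb[t]w_S$. Let $\OO_0$ be the subring with algebraic integer coefficients.

Let $P\in\Gamma$ be the point where $t=x$ and $w_S=\xi_S$. Write $\phi^\sigma$ for the result of applying $\sigma$ to the coefficients $c_l(\phi)$ of $\phi=\sum c_l(\phi)z^l$. Then
\begin{equation}\label{eqn:conj}
\sigma(\phi(P))=(g_\sigma\phi)^\sigma\big|_{z=1/x}\qquad(\phi\in\OO).
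\end{equation}
Define
\[
\|\phi\|=\max_{\sigma,g}\sum_l|\sigma c_l(g\phi)|\,A^{-l}.
\]
This is subadditive and submultiplicative, and $\|t^lw_S\|\le2^{|S|}A^{l+|S|/2}$.

\begin{lem}\label{lem:basis}
Let $b\ge n$ and $b_g$ $(g\in G)$ be integers with $|b_g|\le b$. The space of $\phi\in\OO$ with $\ord(g\phi)\ge b_g$ for all $g$ is spanned by elements of $\OO_0$ with $\|\phi\|\le A^{8Nb^2}$.
\end{lem}
\begin{proof}
Projecting to the eigenspaces of $G$ shows that $\phi$ is a combination of the $t^lw_S$ with $l+|S|/2\le b$. These have size at most $A^{2b}$, and their number $u$ is at most $N(b+1)\le\min\{2Nb,A^b\}$. The conditions on $\phi$ are linear equations whose coefficients are algebraic integers with all conjugates at most $A^{3b}$ in modulus. By Cramer's rule the solutions are spanned by vectors whose entries are zero or signed minors of order less than $u$. For these, $\|\phi\|\le(uA^{3b})^u\le A^{8Nb^2}$.
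\end{proof}

Call $\cS$ \emph{balanced} if $\sigma\mapsto\chi_S(g_\sigma)$ has mean zero on $\fG$ for each $S\in\cS$. Runge's method disposes of the other case.

\begin{lem}\label{lem:Runge}
If $\cS$ is not balanced then $\log|x|\le33Nm^2n^2\log A$.
\end{lem}
\begin{proof}
Suppose that the mean for $S$ is non-zero. The orbit of $(S,1)$ then does not contain $(S,-1)$, so it has at most $m$ elements. The mean therefore has modulus at least $1/m$. Put $b_g=\pm m(n+1)\chi_S(g)-n$, choosing the sign so that $b_{g_\sigma}$ has mean at least $1$. The corresponding linear system has degree $Nn\ge2\gamma$, so it has no base point.

Lemma~\ref{lem:basis}, with $b=2mn$, gives $\phi\in\OO_0$ in this system with $\phi(P)\ne0$. By \eqref{eqn:conj}, $|\sigma\phi(P)|\le\|\phi\|(A/|x|)^{b_{g_\sigma}}$. Since $\phi(P)$ is an algebraic integer, taking the geometric mean gives $|x|\le A\|\phi\|$.
\end{proof}

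\section{Bounds for Regulators}

\begin{lem}\label{lem:reg}
We have $R\le\ff^{1/2}(30\log8\ff)^m$.
\end{lem}
\begin{proof}
Let $K_S$ have degree $d$ and signature $(r_1,r_2)$. It suffices to prove that $R_S\le\ff_S^{1/2}(30\log8\ff)^d$. If $L_S$ is not a field, this follows from the bound $\Reg(K)\le|\disc K|^{1/2}\max\{1,\log|\disc K|\}^{d-1}$; see \cite[Lemma 3.1]{BBG}.

Otherwise let $\chi$ be the character of $L_S/K_S$. Every real place splits in $L_S$, because $g_\sigma=1$ for complex conjugation. With $h$ the class number and $w$ the number of roots of unity, the class number formula gives
\[
R_S=\frac{\ff_S^{1/2}L(1,\chi)}{2^{r_1}(2\pi)^{r_2}}\cdot\frac{h(K_S)\,w(L_S)}{h(L_S)\,w(K_S)}
\le\frac{8d^2}{2^d}\,\ff_S^{1/2}L(1,\chi)\le9\,\ff_S^{1/2}L(1,\chi).
\]
Here we used $h(K_S)\le2h(L_S)$ and $w(L_S)\le8d^2$. Rademacher's convexity bound \cite[Theorem 5]{Rad} gives $L(1,\chi)\le\ff_S^{\eta/2}\zeta(1+\eta)^d$ for $0<\eta\le1/2$. Take $\eta=1/\log8\ff$.
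\end{proof}

\section{An Auxiliary Unit}

\begin{lem}\label{lem:unit}
Suppose that $\cS$ is balanced. Let $\lambda\ge3$ and $\eta=e^{-\lambda}$. There are an integer $k$ with $2\le k\le2R(16m/\eta)^m$ and algebraic units $\beta_\iota$ $(\iota\in I)$ such that
\begin{equation}\label{eqn:beta}
\sigma\beta_\iota=\beta_{\sigma\iota}\quad(\sigma\in\fG),\qquad
\beta_{(S,s)}=\exp(sk\lambda+\delta_{S,s}),\quad|\delta_{S,s}|\le\eta.
\end{equation}
\end{lem}
\begin{proof}
Let $\mathbb T$ be the group of $(y_S)\in(\C^*)^{\cS}$ such that $y_{\bar S}=\overline{y_S}$ and the product of the $|y_S|^s$ over each $\fG$-orbit of pairs $(S,s)$ is $1$. The second condition is empty when $L_S$ is a field. Since $\cS$ is balanced, $\mathbb T$ contains the positive scalars. The units of relative norm $1$ in $\prod L_S$ are the equivariant families of units with $\beta_{(S,-1)}=\beta_{(S,1)}^{-1}$. They form a discrete subgroup $\mathbb U\subset\mathbb T$ by means of $y_S=\beta_{(S,1)}$.

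Each set $v=\{S,\bar S\}$ is an archimedean place of one of the fields $K_S$, and gives a coordinate $l_v=\#v\cdot\log|y_S|$. Discard one coordinate for each orbit where $L_S$ is not a field. Give $\mathbb T$ the product of Lebesgue measure in the remaining coordinates and the probability measure on its maximal compact subgroup.

We claim that $\mathbb T/\mathbb U$ has measure at most $2^mR$. If $L_S$ is not a field, the logarithmic lattice for this orbit has covolume $R_S$. If it is a field, the relative norm maps the unit lattice of $L_S$ onto a sublattice of finite index in that of $K_S$. So the kernel has covolume at most $R_S$ in the coordinates $l_v$. Dividing a unit by its conjugate over $K_S$ shows that twice this kernel comes from $\mathbb U$. The claim follows.

Let $\mathbb B\subset\mathbb T$ be defined by $|l_v|\le\eta/(4m)$ for the retained coordinates and $|\arg y_S|\le\eta/4$ for all $S$. Its measure is at least $(\eta/(8m))^m$, and $|\log y_S|\le\eta/2$ on $\mathbb B$. If $\beta\in\mathbb U\cap\mathbb B\mathbb B^{-1}$, all conjugates of $\beta_\iota-1$ have modulus less than $1$, so $\beta=1$. Thus $\mathbb B$ injects into $\mathbb T/\mathbb U$. Two of the sets $e^{2j\lambda}\mathbb B$, for integers $0\le j\le R(16m/\eta)^m$, must therefore meet modulo $\mathbb U$. Take for $k$ twice the difference of their indices.
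\end{proof}

\section{A Semistable Vector Bundle}\label{sec:bundle}

Let $k\ge2$ and $q\ge2mN(k+1)$ be integers, and put
\[
D=4mnq,\qquad B=(4m-5)nq.
\]
Introduce variables $U_\iota$ for $\iota\in I$. Let $G$ act on $I$ by $g(S,s)=(S,s\chi_S(g))$, and on $\cK[U]$ through both the coefficients and the variables. Fix $S_0\in\cS$ and set
\[
W_{(S_0,s)}=U_{(S_0,s)},\qquad W_{(S,s)}=U_{(S,s)}-U_{(S_0,s)}\quad(S\ne S_0).
\]
Let $\nu$ be the monomial valuation on $\Qb((z))[W]$ with
\[
\nu(z)=q,\qquad\nu(W_{(S_0,s)})=-sk,\qquad\nu(W_{(S,s)})=1-sk\quad(S\ne S_0).
\]

\begin{prop}\label{prop:free}
For every form $\Phi\in\Qb[U]$ of degree $D$ there is a $G$-invariant form $F\in\OO[U]$ of degree $D$ with $\nu(F)\ge B$ and $F(P;U)=\Phi$.
\end{prop}
\begin{proof}
Choose a divisor of degree zero in which each cusp has coefficient $\pm1$. Its class is divisible by $q$. This gives a cyclic cover $\Gamma'\to\Gamma$ of degree $q$, totally ramified at the cusps and unramified elsewhere. Its genus satisfies $2\gamma'-2<qN(n-2)/2$.

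Define a bundle $\cE$ of linear forms on $\Gamma'$ as follows. Away from the cusps it has basis $U_\iota$. Over the cusp attached to $g$, with uniformizer $\varpi$, it has basis $\varpi^{-\nu(W_\iota)}gW_\iota$. Thus $\cE$ has rank $2m$ and degree $(2m-2)N$. We claim that it is semistable.

Let $V\subseteq\bigoplus\cK U_\iota$ be a subspace of dimension $d\ge1$. It determines a subbundle $\mathcal V$ of the trivial bundle on $\Gamma$, and a subbundle $\cE_V$ of $\cE$. Take a basis of the fibre of $\mathcal V$ at the cusp $g=1$ adapted to the filtration given by $\nu$, and let $\wt(V)$ be the sum of the values of $\nu$ on it. Since $q>2k+1$, lifting this to a local basis changes neither these values nor the initial forms. Hence
\[
\deg\cE_V=q\deg\mathcal V+\sum_g\wt(gV).
\]
The maximal destabilizing subbundle of $\cE$ is unique. It is therefore stable under the Galois group of $\Gamma'/\Gamma$, and so equals some $\cE_V$. The displayed degree is unchanged on replacing $V$ by $gV$, so $V$ is $G$-stable too.

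If $\deg\mathcal V<0$ then $\deg\cE_V\le-q+2mN(k+1)\le0$, which is impossible. So $\deg\mathcal V=0$, and $V$ is spanned by forms with constant coefficients. The characters $\chi_S$ are distinct and non-trivial. Hence there are a subspace $V_0\subseteq\Qb^{\cS}$ and a subset $\cS'\subseteq\cS$ such that $V$ is spanned by
\[
\sum_Sc_S(U_{(S,1)}+U_{(S,-1)})\quad(c\in V_0),\qquad U_{(S,1)}-U_{(S,-1)}\quad(S\in\cS').
\]
Project the constant forms in $V$ to the variables with $s=1$. The image is $V_0+\Qb^{\cS'}$ and the kernel is $V_0\cap\Qb^{\cS'}$. If these differ, then $\wt(V)\le d-k\le d-2$. If they coincide, both equal $\Qb^{\cS'}$. The sum of the coordinates is non-zero on this space, so $\wt(V)=d-2$. In either case $\cE_V$ has slope at most $N(1-2/d)\le N(1-1/m)$. This proves the claim.

In characteristic zero, symmetric powers of semistable bundles are semistable \cite[Section 6.4]{Laz}. Twist $\Sym^D\cE$ down by $B$ times each point over a cusp, and by the $qN$ points over $t=x$. The result is semistable of slope
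\[
DN(1-1/m)-BN-qN=(n-1)qN>2\gamma'-2,
\]
so its $H^1$ vanishes. Thus $\Sym^D\cE$ has a section that vanishes to order $B$ over the cusps, equals $\Phi$ at the points over $P$, and vanishes at the other points over $t=x$. Its average over the Galois group of $\Gamma'/\Gamma$ is a form $F_1\in\OO[U]$ with $\nu(gF_1)\ge B$ for all $g$. Take $F=\sum_ggF_1$.
\end{proof}

\section{Upper Bounds for Integral Points}\label{sec:upper}

Put $\mu=1$ if every member of $\cS$ is a pair, and $\mu=2$ otherwise.

\begin{prop}\label{prop:det}
Let $k\ge2$ and $q\ge2mN(k+1)$ be integers. Suppose that $|x|=e^{q\lambda}$ with $\lambda\ge5\cdot10^4m^2n$, and that algebraic integers $\beta_\iota$ satisfy \eqref{eqn:beta} with $\eta=e^{-\lambda}$. Then
\begin{equation}\label{eqn:det}
\log|x|\le4\cdot10^5\,2^nm^3n^2k^\mu\log A.
\end{equation}
\end{prop}
\begin{proof}
Keep the notation of Section~\ref{sec:bundle}, and put
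\[
\ell=4mn,\qquad b=(k+1)\ell,\qquad T=B-nq.
\]

\emph{The columns.} Let $\nu_0$ be the monomial valuation with $\nu_0(z)=q$ and $\nu_0(U_{(S,s)})=-sk$. It is also monomial in the $W_\iota$, and $\nu_0\le\nu\le\nu_0+D$ on forms of degree $D$. Let $\mathcal U$ be the space of $G$-invariant forms $F\in\OO[U]$ of degree $D$ with $\nu_0(F)\ge-D$. It contains the forms given by Proposition~\ref{prop:free}. It is spanned by the sums $\sum_gg(\phi U^j)$ in which $\phi\in\OO$ satisfies
\begin{equation}\label{eqn:ord}
\ord(g\phi)\ge\frac kq\sum_{S\in\cS}\chi_S(g)\bigl(j_{(S,1)}-j_{(S,-1)}\bigr)-\ell\qquad(g\in G).
\end{equation}
We claim that it suffices to use $\phi\in\OO_0$ with $\|\phi\|\le\Omega$, where
\[
\Omega A^b=A^{324Nm^2n^2k^\mu}.
\]
For $\mu=2$ this follows from Lemma~\ref{lem:basis}, since $b\le6mnk$.

For $\mu=1$ and $S=\{i,i'\}$, put $u_{(S,s)}=2t-\alpha_i-\alpha_{i'}-2sw_S$. The product of these two functions is $(\alpha_i-\alpha_{i'})^2$. So they are units of $\OO$, with $\ord(gu_{(S,s)})=s\chi_S(g)$ and $\|u_{(S,s)}\|\le12A\le A^3$. Divide $\phi$ by $\prod u_\iota^{\lfloor kj_\iota/q\rfloor}$, which has at most $k\ell$ factors. Then \eqref{eqn:ord} becomes a condition as in Lemma~\ref{lem:basis} with $|b_g|\le2\ell$. We may therefore take $\|\phi\|\le A^{3k\ell+32N\ell^2}\le\Omega$.

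\emph{The rows.} Write $F=\sum c_{l,j}(F)z^lW^j$. The functionals of the \emph{first kind} are the $c_{l,j}$ with $\nu_0(z^lW^j)\ge-D$ and $\nu(z^lW^j)<B$. For each $j$ there are at most $2\ell$ such $l$, and they satisfy $l<b$. The functionals of the \emph{second kind} are the coefficients of the monomials of degree $T$ in the variables $Z_\iota$ in
\[
F\bigl(P;(\beta_\iota(1+Z_\iota))_\iota\bigr).
\]
Let $J$ and $J'$ be the numbers of monomials of degrees $D$ and $T$ in $2m$ variables. Then
\[
J/J'\le(D/T)^{2m-1}=\Bigl(\frac{2m}{2m-3}\Bigr)^{2m-1}\le150.
\]
The operator $(\sum\beta_\iota\,\partial/\partial U_\iota)^{D-T}$ maps the forms of degree $D$ onto those of degree $T$. By Proposition~\ref{prop:free}, the $J'$ functionals of the second kind are therefore independent on the common kernel of those of the first kind.

Adjoin to them a basis, chosen among the functionals of the first kind, for the span of the latter on $\mathcal U$. This gives $\Lambda\le1201mnJ'$ independent functionals. Evaluating them on $\Lambda$ suitable spanning forms gives a determinant $\mathcal D$ that is a non-zero algebraic integer.

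\emph{The estimate.} Fix $\sigma\in\fG$, and put $\Theta=10^DN\Omega A^b$. Each spanning form satisfies
\begin{equation}\label{eqn:coeff}
\sum_{l,j}|\sigma c_{l,j}(F)|A^{-l}\le2^DN\Omega.
\end{equation}
So the entries of $\sigma\mathcal D$ in rows of the first kind have modulus at most $\Theta$. By \eqref{eqn:conj} and the invariance of $F$, an entry of the second kind is a coefficient of degree $T$ in $F^\sigma(1/x;y)$, where
\[
y_{(S,s)}=\beta_{(\sigma S,s)}\bigl(1+Z_{g_\sigma(S,s)}\bigr).
\]
When all $|Z_\iota|=\eta$, condition \eqref{eqn:beta} gives $|W_\iota(y)|\le5e^{-\lambda\nu(W_\iota)}$. By Cauchy's inequality the entry equals $\sum\gamma_{l,j}\,\sigma c_{l,j}(F)$, where the $\gamma_{l,j}$ do not depend on $F$ and
\[
|\gamma_{l,j}|\le5^D\exp\bigl(\lambda T-\lambda\nu(z^lW^j)\bigr).
\]
Row operations remove the terms with $\nu(z^lW^j)<B$. For the other terms we have $\nu(z^lW^j)\ge B+q\max\{0,l-b\}$, because $\nu(z^lW^j)\ge ql-kD$. So for them $|\gamma_{l,j}|\le5^D|x|^{-n}A^{b-l}$. By \eqref{eqn:coeff} the new entries have modulus at most $\Theta|x|^{-n}$. Hence
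\[
|\sigma\mathcal D|\le(\Lambda\Theta)^\Lambda|x|^{-nJ'}.
\]

Some conjugate of $\mathcal D$ has modulus at least $1$, so $\log|x|\le1201m\log(\Lambda\Theta)$. Also $\Lambda N\le(2\ell+1)JN\le8^D$ and $\log80<4.4$. It follows that
\[
\log|x|\le22000\,m^2nq+1201\,m\log(\Omega A^b).
\]
The first term is at most $q\lambda/2=\frac12\log|x|$, and \eqref{eqn:det} follows.
\end{proof}

\begin{thm}\label{thm:reg}
Let $x$ be an integer with $|x|\ge2A$, and let $\cS$, $m$ and $R$ be as in Section~\ref{sec:descent}. Then
\[
\log|x|\le\exp(3\cdot10^5m^3n)\,\max\{1,R\}^\mu\log A.
\]
\end{thm}
\begin{proof}
By Lemma~\ref{lem:Runge} we may assume that $\cS$ is balanced. We may also assume that $\log|x|\ge\lambda_0=5\cdot10^4m^2n$. Put $q=\lfloor\log|x|/\lambda_0\rfloor$ and $\lambda=\log|x|/q$, so that $\lambda_0\le\lambda\le2\lambda_0$. Lemma~\ref{lem:unit} gives $\beta$ with
\[
k\le2R(16m)^m\exp(10^5m^3n).
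\]
If $q\ge2mN(k+1)$ then \eqref{eqn:det} holds by Proposition~\ref{prop:det}. Otherwise $\log|x|\le6mNk\lambda_0$, and \eqref{eqn:det} holds again. Substituting the bound for $k$ completes the proof.
\end{proof}

\noindent{\bf Remark.} Suppose, as in \cite[Theorem 3]{BMSST}, that $x-\alpha=\kappa\xi^2$ in a field $K=\Q(\alpha)$ of degree $n$. If $\cS$ is the orbit of a pair, $R$ comes from a single subfield of the field $\Q(\alpha_1,\alpha_2,\sqrt{\kappa_1\kappa_2})$ used there, and $\mu=1$. If $n$ is odd and $\cS=\cS_1$, it comes from $K(\sqrt{\kappa\,\mathrm{Norm}(\kappa)})/K$. The height of $\kappa$ does not enter.

\section{Vojta's Inequality with Moving Targets}\label{sec:vojta}

The notation of Sections~\ref{sec:size}--\ref{sec:upper} is not used in this section or the next. Fix $k\ge3$, and let
\[
\pi:\cX=\overline M_{0,k+2}\longrightarrow\cB=\overline M_{0,k+1}
\]
be the universal stable pointed rational curve \cite{Knudsen}. Both spaces are smooth and projective, with simple normal crossings boundaries $\partial$ and $\partial_0$ and interiors $\cX^\circ$ and $\cB^\circ$. In local coordinates adapted to the boundaries, $\pi$ either forgets a coordinate or replaces two boundary coordinates by their product. Put
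\[
\psi=K_\cX+\partial-\pi^*(K_\cB+\partial_0),
\]
and fix sufficiently ample divisors $L$ on $\cX$ and $L_0$ on $\cB$.

\begin{lem}\label{lem:psef}
For each rational $\eps>0$ there is an integer $c=c(k,\eps)$ with the following property. Let $W$ be a smooth complex projective variety of dimension $d\ge1$. Let $\jmath:W\to\cX$ be generically finite onto its image, with $D=\jmath^{-1}(\partial)$ a simple normal crossings divisor, taken reduced. Then
\[
K_W+D+\jmath^*(\eps L+c\pi^*L_0-\psi)
\]
is pseudo-effective.
\end{lem}
\begin{proof}
Normalize $dd^c$ so that it takes the local weights of a metric to its Chern form. On $\cX^\circ$ take the K\"ahler metric of Poincar\'e type
\[
\omega=c_1(L,\|\cdot\|)-\sum_jdd^c\log\log\|s_j\|^{-2},
\]
where the $s_j$ define the components of $\partial$. Define $\omega_0$ on $\cB^\circ$ in the same way. We use the same symbol for a $(1,1)$-form and its Hermitian form.

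These metrics have bounded geometry \cite{Kob}, in the following sense. Near a point with boundary coordinates $z_j^0$, put $z_j=z_j^0e^{\lambda_j\zeta_j}$, where $\lambda_j=-\log|z_j^0|$, and translate the other coordinates. On a polydisc of fixed radius in these charts, the matrix of the metric, its inverse and its derivatives are bounded independently of the point. The map $(z_1,z_2)\mapsto z_1z_2$ becomes
\[
(\zeta_1,\zeta_2)\mapsto(\lambda_1\zeta_1+\lambda_2\zeta_2)/(\lambda_1+\lambda_2).
\]
After a bounded linear substitution with bounded inverse, we therefore have charts $(\zeta_0,\zeta_1,\dots)$ in which $\pi$ forgets $\zeta_0$. Write $\delta_j=\partial/\partial\zeta_j$. The form $\Psi=dd^c\log\omega(\delta_0)$ is the Chern form of a metric on $\psi|_{\cX^\circ}$, and $|\Psi|\ll\omega$. Here and below the implied constants depend only on $k$.

For large $M$ put $\omega_M=\omega+M^2\pi^*\omega_0$. In the frame $\delta_0,M^{-1}\delta_1,M^{-1}\delta_2,\dots$, its matrix differs by $O(1/M)$ in the $C^2$ norm from the block diagonal matrix formed from $\omega(\delta_0)$ and $\omega_0$. Let $v'$ denote the orthogonal projection of a vector $v$ to $\ker d\pi$; it does not depend on $M$. If $\omega_M(e)=1$, the curvature $\mathcal R$ of $\omega_M$ thus satisfies
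\[
-\langle\mathcal R(v,\bar v)e,e\rangle=\Psi(v)\,\omega(e')+O\bigl(\pi^*\omega_0(v)+M^{-1}\omega(v)\bigr).
\]

Let $\Upsilon$ be the density of $(\jmath^*\omega_M)^d$ with respect to a local generator of $K_W+D$. At a point outside $D$ where $\jmath$ is an immersion, sum the last formula over an $\omega_M$-orthonormal basis $e_j$ of the tangent space of $W$. Curvature decreases in subbundles. So, for $v\ne0$ tangent to $W$,
\[
dd^c\log\Upsilon(v)\ge\tau\Psi(v)-O\bigl(\pi^*\omega_0(v)+M^{-1}\omega(v)\bigr),\qquad\tau=\sum_j\omega(e_j').
\]
The number $\tau$ is the squared length of the projection of a unit vertical vector to the tangent space of $W$. Hence
\[
0\le1-\tau\le\frac{\omega_M(v-v')}{\omega_M(v)}\ll\frac{M^2\,\pi^*\omega_0(v)}{\omega(v)},
\]
and so $(1-\tau)|\Psi(v)|\ll M^2\pi^*\omega_0(v)$. Choosing first $M$ and then $c$, independently of $W$, we obtain
\[
dd^c\log\Upsilon\ge\jmath^*(\Psi-\eps\omega-c\pi^*\omega_0).
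\]

We now have a metric on the divisor in the statement whose local weights $\varphi$ are plurisubharmonic outside $D$, with the value $-\infty$ where $\Upsilon=0$. Let $s$ be a local equation of $D$. The density $\Upsilon$ and the weights of $\omega$ and $\omega_0$ are locally bounded above. A local generator of $-\psi$ is a nowhere vanishing logarithmic vector field, so its $\omega$-length along $W$ is at least a constant times $1/|\log|s||$. Thus $\varphi\le O(\log|\log|s||)$ near $D$. For every $\delta>0$, the function $\varphi+\delta\log|s|$ is then plurisubharmonic across $D$. Apply the maximum principle on polydiscs and let $\delta\to0$. This shows that $\varphi$ is locally bounded above, so it too extends. A divisor with a singular metric of semipositive curvature is pseudo-effective.
\end{proof}

For a number field $E$ and $\gamma\in E^*$ put
\[
d(E)=\frac{\log|\disc E|}{[E:\Q]},\qquad
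N_E(\gamma)=\frac1{[E:\Q]}\sum_{\ord_{\mathfrak p}\gamma>0}\log\mathrm{Norm}\,\mathfrak p.
\]

\begin{prop}\label{prop:moving}
Assume \textup{(V)}. For each $k\ge3$ there is $c_k$, depending only on $k$, with the following property. If $[E:\Q]\le r$, and $\rho_1,\dots,\rho_k\in E$ and $X\in\Z$ are distinct, then
\[
(k-\tfrac54)\,h(X)\le\sum_iN_E(X-\rho_i)+d(E)+c_k\sum_ih(\rho_i)+O_{k,r}(1).
\]
\end{prop}
\begin{proof}
Take $\eps$ and $c$ as in Lemma~\ref{lem:psef}. We first show that all $P\in\cX^\circ(E)$ satisfy
\begin{equation}\label{eqn:moving}
h_\psi(P)\le N^{(1)}_\partial(P)+d(E)+3\eps h_L(P)+c\,h_{L_0}(\pi P)+O_{k,\eps,r}(1),
\end{equation}
with the counting function computed over $E$. The sum $N^{(1)}+d$ does not decrease when the field is enlarged, and it increases by $O(1)$ on taking the compositum with a fixed field. So fields of definition cause no difficulty.

We prove \eqref{eqn:moving} on each irreducible subvariety $Z\subseteq\cX_{\Qb}$ meeting $\cX^\circ$, by induction on $\dim Z$. Points are trivial. Otherwise take a resolution $\jmath:W\to Z$ as in Lemma~\ref{lem:psef}. Since $\jmath^*L$ is big, so is $K_W+D+\jmath^*(2\eps L+c\pi^*L_0-\psi)$. Its height is therefore bounded below outside a proper closed subset. Together with (V) for $W$, this gives \eqref{eqn:moving} outside a proper closed subset of $Z$. Apply the induction hypothesis to the components of that subset.

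Now let $P$ be the point $(\rho_1,\dots,\rho_k,\infty,X)$, where $\pi$ forgets $X$, and put $h_0=1+\sum h(\rho_i)$. The implied constants that follow depend only on $k$. We have $h_{L_0}(\pi P)\ll h_0$ and $h_L(P)\ll h(X)+h_0$. The cross-ratio $\lambda=(X-\rho_1)/(\rho_2-\rho_1)$ defines a morphism $\cX\to\mathbb P^1$. It identifies $\pi^{-1}(\cB^\circ)$ with $\cB^\circ\times\mathbb P^1$, and $\cB^\circ$ is open in an affine space. As $\psi$ has degree $k-1$ on the fibres, $\psi-(k-1)\lambda^*(\infty)$ is equivalent to a divisor supported over $\partial_0$. Hence
\[
h_\psi(P)=(k-1)h(X)+O(h_0).
\]
The point $P$ can meet $\partial$ only at primes where two of its $k+2$ entries have the same reduction. So $N^{(1)}_\partial(P)\le\sum N_E(X-\rho_i)+O(h_0)$. It remains to take $\eps$ small in terms of $k$.
\end{proof}

\section{Construction of Large Integral Points}\label{sec:lower}

Let $\phi(s)=s(s-1)(s-2)(s-4)$, and denote its roots by $c_1,\dots,c_4$. We use exceptional curves indexed by representations of $2n+1$ as a sum of four squares. Curves of this kind also occur in the work of Treibich and Verdier \cite{TV}.

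\begin{lem}\label{lem:section}
For every $n\ge1$ there is $s_0\in\Q(X)$ of degree $n$ such that $1-\phi(s_0)/X$ is a square in $\Q(X)$.
\end{lem}
\begin{proof}
Let $(s,w)$ be coordinates on the Hirzebruch surface $\mathbb F_2$, with $w$ of weight $2$. Let $\Sigma$ be the class of $w=0$, so that $\Sigma^2=2$ and the canonical class is $-2\Sigma$. The anticanonical pencil $w^2=1-\phi(s)/X$ has the eight base points $(c_i,\pm1)$. Blow them up, with exceptional curves $E_i^\pm$. We obtain a genus one fibration over the $X$-line, whose fibres have class $-K$.

The fibre $X=\infty$ consists of the curves $w=\pm1$. The fibre $X=0$ consists of the negative section and the four curves $s=c_i$. Every other fibre is irreducible. Indeed, if $1-\phi(s)/X$ were a square in $\C[s]$, the $c_i$ would split into two pairs with equal sums.

By Gauss's theorem, $8n+3=u_1^2+u_2^2+u_3^2$, and we may take all $u_j\equiv1\pmod4$. Let $m_1,\dots,m_4$ be the integers $(1\pm u_1\pm u_2\pm u_3)/4$ with an even number of minus signs. Then $\sum m_i=1$ and $\sum m_i^2=2n+1$. The second equation, read modulo $4$, shows that exactly one $m_i$ differs from $n$ in parity. Put $\delta_i=1$ for that index and $\delta_i=0$ for the others, and consider the class
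\[
Z=n\Sigma-\sum_{i,\pm}\tfrac12(n-\delta_i\pm m_i)E_i^\pm.
\]
We compute $Z^2=Z\cdot K=-1$. The intersection numbers of $Z$ with $w=1$, $w=-1$, the negative section and $s=c_i$ are $0$, $1$, $0$ and $\delta_i$ respectively. So $Z$ meets every component of every fibre non-negatively.

By Riemann--Roch, $Z$ is represented by an effective divisor over $\Q$. Write this as $Z_0+V$, with $Z_0$ a section and $V$ vertical and effective. Since $Z_0^2=-1=Z^2$, we have $Z_0\cdot V+Z\cdot V=0$. Both terms are non-negative, so both vanish and $V^2=0$. By Zariski's lemma $V$ is a combination of whole fibres, and then $Z_0\cdot V=0$ forces $V=0$. Thus $Z$ is a section over $\Q$. It meets the curves $s=\text{constant}$ in $n$ points, so we may take $s_0=s|_Z$.
\end{proof}

\begin{lem}\label{lem:identity}
For every $n\ge1$ there are $f_0,f_1\in\Z[X]$, coprime over $\Q$ and with larger degree $n$, an integer $c$, and $y\in\Z[t]$ such that
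\[
f_0(\phi(s))+sf_1(\phi(s))=y(t)^2\qquad\text{for }s=c+t^2.
\]
\end{lem}
\begin{proof}
Write $s_0=-f_0/f_1$ in lowest terms. Put $g(s)=f_0(\phi(s))+sf_1(\phi(s))$, which is non-zero because $s\notin\Q(\phi(s))$. Let $s_1$ be a root of $g$, and let $X_1=\phi(s_1)$. Then $f_1(X_1)\ne0$ and $s_0(X_1)=s_1$.

Suppose that $X_1\ne0$. By Lemma~\ref{lem:section}, $X-\phi(s_0(X))$ has a zero of even order at $X_1$. Differentiating gives $\phi'(s_1)s_0'(X_1)=1$, so $\phi$ is locally invertible at $s_1$. The zero of $g$ at $s_1$ therefore has the same even order.

The only possible root of odd order is thus $s_0(0)$, and it is one of the $c_i$. So $g$ is a constant times either a square or $s-c_i$ times a square. Multiplying $f_0$ and $f_1$ by a suitable rational number gives the lemma.
\end{proof}

\section{Proofs of Theorems~\ref{thm:odd}, \ref{thm:all} and~\ref{thm:sharp}}\label{sec:proofs}

Let $(X,Y)$ be an integral point on $C$, and put $x=4a_nX$. We may assume that $|x|\ge2A$, and so $Y\ne0$. Take $\cS=\cS_1$ for Theorem~\ref{thm:odd} and $\cS=\cS_2$ for Theorem~\ref{thm:all}. In both cases $m\ge n\ge3$. Lemmas~\ref{lem:cond} and~\ref{lem:reg} give
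\[
\max\{1,R\}\le(2mn)^{mn}Q^{1/2}(120m^2n^2\log8Q)^m\le e^{m^3n}Q^{1/2}(\log8Q)^m.
\]
Apply Theorem~\ref{thm:reg}, with $m=n$ and $\mu\le2$ in the first case, and with $m=n(n-1)/2$ and $\mu=1$ in the second. This proves Theorems~\ref{thm:odd} and~\ref{thm:all}.

For Theorem~\ref{thm:sharp}(a), take $f=f_0+(c+t^2)f_1$ as in Lemma~\ref{lem:identity}. Since $f_0/f_1$ has degree $n$, the polynomial $f$ is squarefree of degree $n$ for all but finitely many $t\in\Z$. Its height satisfies $H\asymp_nt^2$, and $C$ has an integral point with $X=\phi(c+t^2)\sim t^8$. Hence $\theta(n)\ge4$.

Finally assume (V), and let $n\ge k\ge3$. For each root $\rho_i$ of $f$ put $K_i=\Q(\rho_i)$, and consider
\[
\sum_{i=1}^n\bigl(N_{K_i}(X-\rho_i)+d(K_i)\bigr).
\]
The primes $p\le n$ contribute $O_n(1)$. In the notation of Lemma~\ref{lem:local}, a prime $p>n$ contributes at most $\bigl(b+\sum(n_j-1)\bigr)\log p$. If $b=1$ then $v(Y)\ge1$, and otherwise $b\le b(b-1)$. So the sum is at most $\log|Y\Delta|+O_n(1)$. Up to terms $O_n(1)$ we also have
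\[
\log|Y|\le\tfrac n2\log|X|+\tfrac12\log H,\quad
\log|\Delta|\le(2n-2)\log H,\quad
\sum h(\rho_i)\le\log H.
\]
Therefore the $n$ numbers $N_{K_i}(X-\rho_i)+d(K_i)+c_kh(\rho_i)$ have mean at most
\[
\tfrac12\log|X|+(2+c_k/n)\log H+O_{n}(1).
\]
Choose the $k$ smallest, and let $E$ be the compositum of the corresponding $K_i$. Then $[E:\Q]\le n^k$, $d(E)\le\sum d(K_i)$ and $N_E(X-\rho_i)\le N_{K_i}(X-\rho_i)$. Proposition~\ref{prop:moving} now yields
\[
\theta(n)\le\frac{2k}{2k-5}\Bigl(4+\frac{2c_k}n\Bigr).
\]
The case $k=3$ shows that $\theta(n)$ is finite. Letting $n\to\infty$ and then $k\to\infty$ gives $\limsup\theta(n)\le4$. With part (a), this completes the proof of Theorem~\ref{thm:sharp}.

\end{document}
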